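\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\kk}{\mathbf k}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\mer}{\mathfrak m}
\newcommand{\Diam}{\mathrm{Diam}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\len}{\operatorname{length}}
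\newcommand{\new}[1]{\textit{#1}$^\dag$}

\begin{document}

\title{Jones slopes are boundary slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{boundary slopes, diameter, colored Jones polynomial, Slope Conjecture}

\begin{abstract}
We prove the Slope Conjecture of Garoufalidis: every Jones slope of every knot in the 3-sphere is the boundary slope of an essential surface. So is every finite slope of the Newton polygon of the minimal recurrence of the colored Jones polynomial. This gives a lower bound on the boundary slope diameter of an arbitrary knot.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ and $M$ its exterior. A properly embedded surface in $M$ is \textit{essential} when it has neither a compression nor a boundary compression. Its boundary curves, if any, have a common slope in $\Q\cup\{\infty\}$, a \textit{boundary slope} of $K$. By a theorem of Hatcher \cite{H}, a knot has finitely many boundary slopes. We write $\Diam(K)$ for the largest finite one minus the smallest.

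A lower bound on $\Diam(K)$ requires a supply of essential surfaces. Culler and Shalen \cite{CS99} used the character variety to prove $\Diam(K)\ge2$ when $K$ is non-trivial and $\infty$ is not a boundary slope. Ichihara and Mizushima \cite{IM} used the Hatcher--Oertel classification to prove $\Diam(K)\ge 2\,\mathrm{cr}(K)-6$ for Montesinos knots. Here we show that the colored Jones polynomial supplies essential surfaces for every knot.

\subsection{}
Let $J_K(n)$ be the Kauffman bracket, in the variable $A$, of the zero-framed knot $K$ colored by the $n$-dimensional representation. Let $d_+(n)$ and $d_-(n)$ be its highest and lowest degrees in $q=A^{-4}$. For large $n$ they are quadratic quasi-polynomials \cite{GL1,G2}. The cluster points of $4d_\pm(n)/n^2$ are the \textit{Jones slopes} of $K$. Our main result is the Slope Conjecture of Garoufalidis \cite{G1}.

\begin{theorem}\label{Thm:Main}
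For every knot $K$ in $S^3$, every Jones slope of $K$ is a boundary slope of $K$.
\end{theorem}

This was known for several families, including adequate knots \cite{FKP}, their iterated cables \cite{KT}, graph knots \cite{MT}, 2-fusion knots \cite{GV}, many Montesinos knots \cite{GLV} and certain Whitehead doubles \cite{BMT}. In those works the degree is computed and a surface with the same slope is then exhibited.

\begin{corollary}
For every knot $K$ we have
\[
\Diam(K)\ \ge\ \limsup_{n\to\infty}\frac{4\,(d_+(n)-d_-(n))}{n^2}.
\]
\end{corollary}
\begin{proof}
The right side is a difference of two Jones slopes.
\end{proof}

For an alternating knot the right side is $2\,\mathrm{cr}(K)$, the bound given by the checkerboard surfaces.

\subsection{}
Let $\sM$ act on sequences by multiplication by $A^{2n}$, and let $\sL$ be the shift $n\mapsto n+1$. The \textit{minimal recurrence} $\widehat A_K$ is the operator of least order in $\sL$, with coprime coefficients in $\Q(A)[\sM]$, which kills $J_K(n)$ for large $n$. An edge of its Newton polygon has slope $i/j$ if it is parallel to the exponent vector of $\sM^i\sL^j$.

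\begin{theorem}\label{Thm:Newton}
Every finite slope of the Newton polygon of $\widehat A_K$ is a boundary slope of $K$.
\end{theorem}

\begin{remark}
For the classical $A$-polynomial the corresponding theorem is in \cite{CCGLS}, and it was proposed in \cite{G1} to reach Theorem \ref{Thm:Main} through the AJ conjecture. However, the classical limit of $\widehat A_K$ can have factors which the $A$-polynomial lacks \cite{LLS}. We do not compare the two. We also make no assertion about the linear terms of $d_\pm(n)$.
\end{remark}

The proof is modeled on the construction of surfaces from actions on trees \cite{CS83}. A Jones slope gives a functional on the skein module of $M$, with values in a valued field. It need not come from a representation. It is, however, carried by connections which are flat to a fixed precision. Such a connection gives a measured lamination of the right slope, possibly a compressible one. We show that compressions can be imitated by changes of gauge without losing the functional, provided that they are made continuously for all the laminations at once. If the slope is not a boundary slope, we construct such a process which no lamination survives.

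We use the lattice description of skein modules, going back to \cite{BFK}, and an induction of the kind used in \cite{BD}. The topological arguments adapt least area disk replacement \cite{MSY}, the incompressibility criterion of Floyd and Oertel \cite{FO}, and the parallelity bundle \cite{La}.

The functional is constructed in Section \ref{Sec:Functional}, and the connections carrying it are studied in Section \ref{Sec:Connection}. In Section \ref{Sec:Pattern} we define two moves on laminations and imitate them by changes of gauge. In Section \ref{Sec:Complexity} we estimate their effect on a complexity and finish the proof.

\section{Jones slopes and skein functionals}\label{Sec:Functional}

Both theorems are clear for the unknot, so let $K$ be non-trivial. Then $M$ is irreducible and $\partial M$ is incompressible. By \cite{JR}, $M$ has a triangulation $\tau$ with a single vertex, which lies on $\partial M$, and with no normal 2-sphere. We fix $\tau$ and a piecewise flat metric. The two boundary triangles give $\partial M$ a linear structure. A dagger marks terminology made for this paper.

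\subsection{Functionals of a given slope}
Give $\Q((h))$ the absolute value which is trivial on $\Q$ and has $\log|h|=-1$. Put $A=\exp h$.

\begin{definition}
Let $s\in\Q$. A \new{functional of slope $s$} is a non-zero function $f$ on framed links in $M$, with values in a complete valued extension $\KK$ of $\Q((h))$, which satisfies the Kauffman relations and the following conditions.
\begin{itemize}
\item[(F1)] Adding a meridian of $K$ near $\partial M$ multiplies $f$ by a constant $\mu$ with $|\mu|>1$.
\item[(F2)] Let $\beta$ be the linear measured foliation of slope $s$ on $\partial M$ for which a straight meridian has measure $\log|\mu|$. There is a constant $R$ such that
\[
\log|f(L)|\le R+\cost(\alpha),\qquad
\cost(\alpha):=\beta(\alpha\cap\partial M)+R\len(\alpha\setminus\partial M),
\]
whenever the link $L$ is a small perturbation of a union $\alpha$ of closed polygonal curves in $M$.
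\end{itemize}
\end{definition}

\begin{proposition}\label{Prop:Functional}
Let $s_0$ be a Jones slope of $K$ or a finite slope of the Newton polygon of $\widehat A_K$. Then functionals of slope $s$ exist for rational numbers $s$ arbitrarily close to $s_0$, possibly equal to it.
\end{proposition}

\begin{theorem}\label{Thm:Functional}
If a functional of slope $s$ exists, then $s$ is a boundary slope.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{Thm:Main} and \ref{Thm:Newton}]
By these two statements, $s_0$ is in the closure of the set of boundary slopes. This set is finite.
\end{proof}

We prove the proposition in this section, and Theorem \ref{Thm:Functional} in the remaining ones.

\subsection{Growth of spin networks}
For a framed link $L\subset M$, let $\langle L\rangle(n)$ be the bracket of $L\cup K$ in $S^3$, with $K$ colored by $n$ as above. We identify sequences which agree for large $n$. They form a vector space over $\kk=\Q(A)(\sM)$. Adding to $L$ a curve of slope $i/j$ on $\partial M$ acts on $\langle L\rangle$ by an operator of the form
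\begin{equation}\label{Eq:Peripheral}
\pm A^{*}\sM^i\sL^j\pm A^{*}\sM^{-i}\sL^{-j},
\end{equation}
and the meridian acts by $\mu=-\sM-\sM^{-1}$; see \cite{FG}. For an integer $b\ne0$ we give $\kk$ the Gauss norm with $\log|\sM|=b$. It is invariant under $\sM\mapsto A^2\sM$.

\begin{lemma}\label{Lem:Growth}
Let $\Theta\subset M$ be a framed trivalent graph, and let $v_c=\langle\Theta_c\rangle$ for each coloring $c$ of its edges. The $v_c$ span a finite-dimensional $\kk$-space. For any non-archimedean seminorm on it, $\log\|v_c\|\le C(|c|+1)$ for some $C$.
\end{lemma}
\begin{proof}
Put $v_c=0$ for inadmissible $c$. By the fusion rules, $v_c(n)$ is a finite multisum of products of signs, quadratic powers of $A$, quantum factorials and their inverses. Hence it is $q$-holonomic in $(n,c)$, and remains so when $c$ is restricted to an affine sublattice \cite[Section 5]{GL2}. We prove the lemma on each such sublattice, by induction on its rank $r$.

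Choose coordinates $c_1,\dots,c_r$ on it. Holonomicity means that the operators of degree at most $j$, applied to our function, span a space of dimension $O(j^{r+1})$. So some non-zero polynomial in the $r+2$ operators $\sM,A^{c_1},\dots,A^{c_r}$ and the shift of $c_1$ kills it. This is a recurrence in $c_1$ with coefficients in $\Q[A,\sM,A^{c_1},\dots,A^{c_r}]$.

The extreme coefficients are non-zero when $c$ lies outside finitely many affine hyperplanes. A non-zero Laurent polynomial in $A$ with $j$ terms vanishes at $A=1$ to order less than $j$. So the absolute values of these coefficients are then bounded below, while those of all coefficients are bounded above. We can therefore lower $|c_1|$ repeatedly, losing a bounded factor each time, until $c_1$ is bounded or $c$ is on one of the hyperplanes. There the induction hypothesis applies.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Functional}}
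For $N\ge1$ let $\cD=\kk[\sL^{\pm N}]$. It is a left and right principal ideal domain. Let $Q=\sum a_j\sL^{Nj}$, with $a_j\in\Q[A,\sM]$, generate the annihilator of $J_K$ in $\cD$.

We first choose $N$ so that the Newton polygon of $Q$ has an edge of slope $s_0$. For a slope of $\widehat A_K$ take $N=1$. For a Jones slope take a period of $d_\pm$. On some residue class modulo $N$, the highest (or lowest) $A$-degree of $J_K(n)$ is a polynomial $-s_0n^2+O(n)$. Relative to it, the term $a_j\sL^{Nj}J_K$ has degree $2n(\deg_{\sM}a_j-s_0Nj)+O(1)$. The terms sum to zero, so $\deg_{\sM}a_j-s_0Nj$ is extremal for two values of $j$.

Now take $|b|$ large, with $b>0$ for an upper edge and $b<0$ for a lower one. There is a rational $s=s_0+O(1/b)$ for which $\log|a_j|-bsNj$ is maximal for two values of $j$. Complete $\cD$ for the multiplicative norm with $\log|\sL|=-bs$, obtaining $\widehat\cD$. A unit of $\widehat\cD$ has only one dominant term. Hence $Q$ is not a unit, and $\widehat\cD\otimes_\cD\cD J_K\neq0$.

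Let $\cV$ be the $\kk[\sL^{\pm1}]$-module generated by all $\langle L\rangle$. Each $v_c$ is holonomic in $n$, so $\cV$ is finite-dimensional by Lemma \ref{Lem:Growth}. As a $\cD$-module it is thus a direct sum of cyclic modules. The ring $\widehat\cD$ is torsion-free over $\cD$, hence flat. So some summand $\cD/\cD Q'$ has $\widehat\cD/\widehat\cD Q'\ne0$. The ideal $\widehat\cD Q'$ is closed, and the quotient norm gives a non-zero seminorm on $\cV$. Replacing it by $\max_{0\le i<N}|\sL|^{-i}\|\sL^iv\|$, we get $\|\sL v\|=|\sL|\,\|v\|$. By \eqref{Eq:Peripheral}, a straight curve $c$ on $\partial M$ then acts with norm at most $\exp\beta(c)$.

Let $\KK$ be the completion of $\kk$. Some $\langle L\rangle$ has non-zero seminorm. Take a bounded $\kk$-linear map $\cV\to\KK$ which does not vanish on it, and let $f$ be the resulting function of links. Then (F1) holds.

To prove (F2), take a basis $c_0,c_1$ of straight curves on $\partial M$, with $c_0$ of slope $s$. Choose a 2-complex $X$ which cuts $M$ into balls, and consists of a torus parallel to $\partial M$, the vertical annuli over $c_0$ and $c_1$ in the collar it cuts off, and a part outside this collar. Its dual graph collapses to a bouquet whose loops are $c_0$, $c_1$ and some others. Suppose that $L$ meets the annulus over $c_0$ in $n_1$ points, and the part of $X$ off the two annuli in $n_2$ points. Then $L$ runs $n_1$ times over the loop $c_1$ and at most $n_2$ times over the other loops, $c_0$ excepted.

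At $h=0$, by classical invariant theory, $L$ is a polynomial in traces of products of at most three distinct loops, of no greater degree in any loop. The links of bounded multidegree span a finite free $\Q[[h]]$-module, with a basis of spin networks, so Nakayama's lemma lifts this statement. Thus $L$ is a $\Q[[h]]$-combination of links obtained from links of total degree at most $3n_2$ by adding boundary curves $c_0$, $c_1$, $c_0c_1$, at most $n_1$ of them of the last two kinds. By Lemma \ref{Lem:Growth},
\[
\log|f(L)|\le\beta(c_1)\,n_1+C(n_2+1).
\]
Finally move $X$ by a compact family of isotopies which translate $\partial M$ uniformly and move interior points in all directions. The average of the right side is at most $C'+\beta(\alpha\cap\partial M)+C'\len(\alpha\setminus\partial M)$. This proves (F2). \qed

\section{Almost flat connections}\label{Sec:Connection}

From now on we fix a functional $f$ of slope $s$. We show that it is carried by almost flat connections, and that this persists under changes of gauge which depend on the connection.

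\subsection{Connections}
Choose a simplicial linear subdivision $\tau_0$ of $\tau$ as follows. The boundary vertices lie on finitely many leaves of $\beta$, which are unions of edges, and a straight meridian $\mer$ is an edge loop. Let $\tau_1$ be a fine edgewise subdivision of $\tau_0$, to be specified in Section \ref{Sec:Pattern}. We take $\tau_0$ so fine that, whatever $\tau_1$ is, any two vertices of $\tau_1$ in a simplex of $\tau_0$ are joined in it by an edge path of cost at most $10^{-7}$.

Let $V$ and $E$ be the sets of vertices and edges of $\tau_1$, and let $G=\mathrm{SL}_2$. A \textit{connection} is a point $x=(g_e)$ of $G^E$. The product along an edge path $\alpha$ is $\hol(\alpha)$. The gauge group $G^V$ acts by $g_e\mapsto\gamma_vg_e\gamma_{v'}^{-1}$, for $e$ from $v$ to $v'$. For a triangle $\nu$, let $X_\nu$ be the traceless part of $\hol(\partial\nu)$.

We regard these groups as Berkovich spaces over $\KK$ \cite{Be}. Points are represented over complete algebraically closed fields with value group $\mathbb R_{>0}$, enlarged when necessary. Let $\|g\|$ be the largest absolute value of an entry, and put $\kappa=\exp(10^{-4})$ and $\rho=\exp(-1/10)$. We use three compact sets:
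\begin{align*}
Y_0&=\{\log\|g_e\|\le\cost(e)\text{ for all }e\},\\
Y&=\{\log\|g_e\|\le\cost(e)\text{ for }e\subset\partial M,\ \ \|g_e\|\le\kappa\text{ for all }e\}\supset Y_0,\\
\cS&=\{x\in Y:\ \|X_\nu\|\le\sqrt\rho\text{ for all }\nu,\ \ |\tr\hol(\mer)|=|\mu|\}.
\end{align*}
The points of $\cS$ are \new{almost flat}.

The group $G$ acts on its Bruhat--Tits tree. Let $o$ be the standard base point, and scale the metric so that $d(o,go)=10^4\log\|g\|$. For $x\in\cS$ the holonomy of each triangle fixes the ball of radius $250$ about $o$. An edge path is \new{short} if the holonomy of each initial segment moves $o$ by at most $20$.

\subsection{A deformed Koszul complex}
Let $\cO$ denote the functions on $G^E$, polynomial or analytic according to context.

\begin{lemma}\label{Lem:Complex}
There is a finite-dimensional graded $G^V$-module $W=W_\mer\otimes\bigotimes_\nu W_\nu$, in degrees $\le0$ and trivial of rank one in degree $0$, and an equivariant differential $d=d_\mer+\sum d_\nu$ on $\cO\otimes W$, such that the following hold.
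\begin{enumerate}
\item $d_\nu=\sum h^kd_{\nu,k}$, where $d_{\nu,0}$ is the Koszul differential of the three coordinates of $X_\nu$, up to rational factors. Also $d_\mer=\mu^{-1}\sum h^kd_{\mer,k}-1$, with $d_{\mer,0}=\pm\tr\hol(\mer)$.
\item The entries of $d_{\nu,k}$ and $d_{\mer,k}$ are rational combinations of products of at most $2k$ left or right invariant vector fields and of one entry of $g_e$ for each edge $e$ of $\partial\nu$ or $\mer$, respectively.
\item $f$ gives a functional on the polynomials which is non-zero on the invariants, vanishes on the image of $d$, and is bounded for the supremum norm on $Y_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $\Q[[h]]$ the Temperley--Lieb category, with idempotents split, is braided equivalent to Drinfeld's category; see \cite{Ka}. The objects and morphisms of the latter are those of $\mathfrak{sl}_2$-modules. A tangle acts in it by a series whose coefficient of $h^k$ is a rational combination of diagrams with $k$ chords. Let $H$ be a regular neighborhood of the 1-skeleton of $\tau_1$, in a slight enlargement of $M$. Cut $H$ along the disks dual to the edges. By the Peter--Weyl decomposition, the skein module of $H$, with legs near the vertices colored by a $G^V$-module $W$, is $(\cO\otimes W)^{G^V}$.

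Attach a tangle in a collar of $\partial H$. A strand along $e$ multiplies by entries of $g_e$. At a vertex, a chord ending on the bundle of strands along an edge acts by an invariant vector field. This description holds in the presence of further legs of arbitrary colors. On invariants, a chord ending on such a leg can be replaced by the gauge action on the other factors. So the tangle acts by an equivariant operator on all of $\cO\otimes W$, of the form (2), and skein relations among tangles hold among these operators.

For a triangle $\nu$, take its attaching annulus in $\partial H$, with two adjacent marked points. In a collar of this annulus let $\cap$ and $\cup$ be the cap and cup which go the long way round. Let $r$ be the rotation which moves each point to the position of the other. Inserting the Jones--Wenzl projector on the two points, we get
\[
W_\nu:\qquad \mathbf 1\xrightarrow{\ \cup\ }\mathfrak{sl}_2\xrightarrow{\ r-r^{-1}\ }\mathfrak{sl}_2\xrightarrow{\ \cap\ }\mathbf 1 .
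\]
Both $r$ and $r^{-1}$ interchange the long and the short cap, and likewise the cups. Hence consecutive maps compose to zero. At $h=0$ the maps are non-zero multiples of $X_\nu$, $[X_\nu,\cdot\,]$ and $\tr(X_\nu\,\cdot\,)$. Let $W_\mer$ be $\mathbf 1\to\mathbf 1$, with the map $\mu^{-1}\mer-1$, where $\mer$ is placed on the outer side of $\partial H$. The annuli used are disjoint, so the operators commute. With the usual signs they form a complex satisfying (1) and (2).

Extend $f$ from the invariants by the equivariant projection. In $M$ the long cap is a multiple of the short cap, which the projector kills. Together with (F1) this gives $f\circ d=0$. If $\psi=\sum\psi_n$ is the Peter--Weyl decomposition, with $n\in\mathbb N^E$, then the supremum of $|\psi|$ on $Y_0$ is $\max_n\|\psi_n\|\exp\sum n_e\cost(e)$. Here $\|\psi_n\|$ is the largest coefficient in a rational basis. A rational invariant of type $n$ is a $\Q[[h]]$-combination of links with at most $n_e$ strands along $e$. So (F2) gives the bound.
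\end{proof}

\subsection{Localization}
The operator $d$ has infinite order, and can be localized only down to the scale $\rho$. Embed $Y$ in the affine space of matrix entries. Let $\pi(x)$ be the point of this affine space given by
\[
|\psi|_{\pi(x)}=\max_I|\partial^I\psi(x)|\,\rho^{|I|}.
\]
Factorials are omitted, as they have absolute value one. The map $\pi$ is continuous. Two points have the same image exactly when they have representatives at distance at most $\rho$. A union of fibers of $\pi$ is called \new{saturated}. The sets $Y_0$ and $\cS$ are saturated.

\begin{lemma}\label{Lem:Local}
\textup{(1)} Each fiber of $\pi$ is an intersection of Laurent domains. Hence $R^i\pi_*\cO=0$ for $i>0$.
\textup{(2)} The operator $d$ makes $\pi_*\cO\otimes W$ a complex of sheaves on $\pi(Y)$.
\textup{(3)} This complex is exact outside $\pi(\cS)$.
\end{lemma}
\begin{proof}
(1) Let $y\in\pi(Y)$. Call a polynomial $\psi$ stable if $|\partial^I\psi|_y\,\rho^{|I|}<|\psi|_y$ for all $I\ne0$. On the fiber we have $|\psi|\le|\psi|_y$ for all $\psi$, with equality for stable $\psi$. These conditions also define the fiber, because $\partial^I\psi$ is stable when $I$ is maximal with $|\partial^I\psi|_y\,\rho^{|I|}=|\psi|_y$. The vanishing follows from Tate's acyclicity theorem and proper base change.

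(2) The flow of a rational invariant vector field preserves the fibers for times of absolute value at most $\rho/\kappa$. By Cauchy's estimate, a product of $2k$ such fields has norm at most $(\kappa/\rho)^{2k}$ on bounded functions on a saturated open set. So the series converge, and the terms with $k\ge1$ have norm at most $\kappa^5\rho^{-2}|h|<\rho$.

(3) If $|\tr\hol(\mer)|<|\mu|$ at $x$, then $d_\mer$ is invertible near the fiber of $x$. If $\|X_\nu\|>\sqrt\rho$ at $x$, then one coordinate of $X_\nu$ exceeds $\sqrt\rho$ near the fiber. The corresponding Koszul contraction $k$ has norm less than $1/\sqrt\rho$. Hence $dk+kd-1$ has norm less than one, and $dk+kd$ is invertible.
\end{proof}

Let $P$ be a compact space of parameters and $Z\subset P\times Y$ a compact saturated set. Pull the complex back to $\pi(Z)\subset P\times\pi(Y)$, and let $\HH(Z)$ be its hypercohomology in degree zero. An invariant polynomial $\omega$ has a class in $\HH(Z)$. We say that $Z$ \new{carries} $\omega$ if this class is non-zero. The empty set carries nothing.

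By Lemma \ref{Lem:Local}(3), $\HH(Z)=\HH(Z\cap(P\times\cS))$. By Lemma \ref{Lem:Local}(1) and Tate's theorem, $\HH(Y_0)$ is the cokernel of $d$ on functions defined near $Y_0$. So Lemma \ref{Lem:Complex}(3) gives:
\begin{equation}\label{Eq:Start}
\text{if $f(\omega)\ne0$, then $Y_0\cap\cS$ carries $\omega$.}
\end{equation}

\subsection{Change of gauge}
Let $Z\subset P\times\cS$ be compact and saturated, and let $0<\delta\le1/4$. A \new{rule} on $Z$ consists of a finite cover by saturated open sets $U_i$ and, for each $i$ and each interior vertex $v$, an edge path $\alpha_{i,v}$ from $v$ which is short on $U_i$. We require that the point $o_{i,v}=\hol(\alpha_{i,v})\,o$ be within $1/2$ of $o$ on $U_i$, and within $\delta$ of $o_{j,v}$ on $U_i\cap U_j$.

Let $\widetilde Z$ be the compact set of all $(p,x,\gamma)$ such that $(p,x)\in Z$, $\gamma_v=1$ on $\partial M$, and, at interior vertices,
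\begin{equation}\label{Eq:Constraint}
d(\gamma_v^{-1}o,\ o_{i,v})\le\delta\qquad\text{whenever }(p,x)\in U_i .
\end{equation}
We also require that all the matrices of $\gamma x$ have norm less than $\kappa$ on $\widetilde Z$. The \new{result} $Z'$ of the rule is the saturation of the set of these $(p,\gamma x)$, intersected with $P\times\cS$.

\begin{lemma}\label{Lem:Gauge}
If $Z$ carries $\omega$, then so does $Z'$.
\end{lemma}
\begin{proof}
We construct maps $\HH(Z')\to\HH(\widetilde Z)\to\HH(Z)$ which preserve the class of $\omega$. Here $\HH(\widetilde Z)$ is defined with the radius $\rho/\kappa^2$ in the variables $x$, and with $\gamma$ as an analytic parameter. Parts (1) and (2) of Lemma \ref{Lem:Local} hold in this setting with the same proofs. By (1), the smaller radius may be used for $\HH(Z)$ as well.

The first map is $\psi\mapsto\gamma^{-1}\psi(\gamma x)$. It commutes with $d$ by equivariance. It respects saturation because $\gamma$ multiplies distances by at most $\kappa^2$.

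For the second, consider the part of $\widetilde Z$ above one point of $\pi(Z)$. Since the paths are short, \eqref{Eq:Constraint} is a saturated condition. It is an upper bound on $\|\gamma_v\hol(\alpha_{i,v})\|$. So this part is an intersection of Laurent domains, and the projection to $\pi(Z)$ has no higher direct images. A germ of the direct image is a function $\psi(x,\gamma)$, defined for $x$ near the fiber and for $\gamma$ satisfying \eqref{Eq:Constraint} with a slightly larger $\delta$.

This domain is invariant under left multiplication of $\gamma$ by the affinoid group $\{\|\gamma_v\|\le1\}$ of the interior vertices. Average $\psi$ over that group. In other words, take the constant Peter--Weyl component, which is a bounded operation in residue characteristic zero. Averaging commutes with $d$, which does not involve $\gamma$. The average has zero derivative in $\gamma$.

Moreover the average is independent of $\gamma$. Indeed, for fixed $x$ the allowed points $\gamma_v^{-1}o$ form an intersection of balls in a tree. Any two are joined inside it by a segment, which is swept out by an annulus in a one-parameter subgroup. So the average equals its value at $\gamma_v=\hol(\alpha_{i,v})^{-1}$, for any available $i$. This is an analytic function of $x$ alone. We obtain a map of complexes of sheaves, and it fixes $\omega$.
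\end{proof}

\section{Patterns and their realization}\label{Sec:Pattern}

We now return to the coarse triangulation $\tau$. The aim of this section is Proposition \ref{Prop:Survive}.

\subsection{Patterns}
A \textit{foliation} of a disk or sphere $\Sigma$ will mean a decomposition into finitely many triangles, each foliated by the levels of an affine function, possibly constant, with matching transverse measures. Let $T(\Sigma)$ be the metric quotient of $\Sigma$ for the transverse path pseudo-metric. The foliation is \new{tame} if no leaf meets a triangle at two different levels. Then $T(\Sigma)$ is a finite tree, and the distance between two points is the measure of the leaves separating them. It is attained by a path whose number of segments is bounded in terms of the number of triangles.

A \new{pattern} $\lambda$ consists of a length $w_e$ for each edge of $\tau$ and a weighted system of disjoint arcs in each face, with total weight $w_e$ on $e$. Arcs may return to the same edge. We require that the resulting foliation of the boundary of each tetrahedron be tame, and that $\lambda$ be $10^4\beta$ on $\partial M$. Each face or tetrahedron $\Delta$ has a tree $T_\Delta$, which for a tetrahedron is $T(\partial\Delta)$. An integral pattern gives a surface, whose \textit{pieces} are disks spanning the curves on the tetrahedra.

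The \textit{area} $|\lambda|$ is $\sum w_e$. For a surface or a disk, the area is the number of intersections with the edges of $\tau$. For an edge $e$ of $\Delta$, let $d_\Delta(e)\le w_e$ be the distance between its ends in $T_\Delta$. Let $\xi(\lambda)$ be the vector of all $w_e$ and all $d_\Delta(e)$, for tetrahedra $\Delta$. The \new{defect} is $\sum(w_e-d_\Delta(e))$ over the same pairs. Patterns of defect zero are \textit{normal}: they consist of triangles and quadrilaterals, and are determined by $\xi$.

Let $\varphi$ map the boundary of a ball or disk to a tree, and let $y_0$ be a base point on the boundary. The \new{cone} on $\varphi$ sends the point with polar coordinates $(r,y)$ to the point of $[\varphi(y_0),\varphi(y)]$ whose distance from $\varphi(y_0)$ is
\[
\min\bigl\{d(\varphi(y_0),\varphi(y)),\ r\max\nolimits_{y'}d(\varphi(y_0),\varphi(y'))\bigr\}.
\]
The \new{standard position} of a pattern is the foliation of $M$ given by constant speed on the edges, and by cones on the interior faces and then on the tetrahedra.

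\subsection{Two moves}

\subsubsection{Tightening}
Fix a small $\theta>0$, depending only on $\tau$. Let $e$ be an edge of a face or tetrahedron $\Delta$. For $y\in[0,w_e]$ let $g(y)$ be the distance in $T_\Delta$ from $0$ to $y$, and put $g'(y)=\max\{g(y),y-2\theta\}$. Pair each point where $g'$ decreases with the last preceding point at which $g'$ has the same value. Delete the paired points, and in every face at $e$ join the arcs which ended at them. Discard closed leaves inside faces.

This is the \new{tightening} of $(\Delta,e)$. It lowers the area by $\min\{w_e-d_\Delta(e),2\theta\}$, and we call it \new{complete} if this is less than $2\theta$. For a surface it is an isotopy across bigons in $\Delta$, followed by \new{cleaning}. By cleaning we mean compressions along disks of area zero and deletions of components of area zero, which make all the pieces disks again.

\subsubsection{Cutting}
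Let $w$ be a normal pattern. Let $\Lambda_w$ be its measured lamination, split open along the leaves through vertices of the trees. Let $N$ be a complementary region, completed by its boundary leaves. It meets each simplex in contractible \textit{cells}, each corresponding to a point of the tree of that simplex.

Let $D\subset N$ be an embedded disk in the interior of $M$ with boundary in a leaf, meeting faces in arcs and tetrahedra in disks. Attach to $D$ a collar transverse to $\Lambda_w$, of small measure $t$, and call the result $D^+$. The \textit{depth} of a point is zero on $D$ and increases to $t$ across the collar. Let $\Gamma$ be the intersection of $D^+$ with the 2-skeleton.

Suppose that $|\xi(\lambda)-\xi(w)|\le\varepsilon$. Identify the faces with round disks and draw both $\Lambda_w$ and $\lambda$ by straight chords, the two measures on each edge being proportional. On an edge missed by $\Lambda_w$, use a fixed non-atomic measure which vanishes near $D$. We take $\Gamma$ polygonal, with its collar arcs straight and inside the straight triangles spanned by the vertices.

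Slide $\partial D^+$ in its leaf so close to the 2-skeleton that the boundary of each component of $D^+\cap\Delta$ may be regarded as a loop in $\partial\Delta$. Choose a root on $\partial\Delta$ in each cell. Foliate the component by joining the two ends of every excursion of this loop away from the root of its cell, in the tree $T_\Delta$ of $\lambda$. When $\lambda$ is a surface, this is its intersection with $D^+$: span each curve near the cell by a pushed-in copy of its side not containing the root.

Fix an end of $\Gamma$ as base point, and let $g$ be the distance from it in $T(D^+)$. Each leaf $c$ cuts off a disk $D_c\subset D^+$ missing the base point. The \new{cut of size $\sigma$} is the surgery along $D_c$ of all leaves with $g>g_0$, innermost first, followed by cleaning. Here $g_0$ is chosen so that these leaves meet $\Gamma$ in measure $\sigma$. For a circle $c$ the surgery is a compression. For an arc it is an isotopy across $D_c$ and over $\partial D^+$. On the pattern, new arcs run along both sides of the sets $\Gamma\cap\{g>g_1\}$ for $g_1>g_0$, and two intervals of length $\max\{g-g_0,0\}$ are inserted where $D$ crosses an edge.

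We always take $t$ small depending on $w$ and $D$, and then $\varepsilon$ and $\sigma$ much smaller. A move is defined when the foliations it involves are tame. It alters arcs of total measure at most $C\theta$ or $C\sigma$, where in the second case $C$ depends on $D$. Since distances count separating leaves, the trees, the vector $\xi$ and the standard position change by at most a similar amount. For a tightening this amount is at most a constant times the area removed.

\subsection{Realization}
Let $x\in\cS$. A \new{section} $u$ of $x$ consists of continuous maps $u_v$ from the open stars of the vertices of $\tau_1$ to the unit ball about $o$, with $u_v=g_eu_{v'}$ on overlaps. Connections at distance at most $\rho$ have the same sections. We approximate paths in $M$ by edge paths. Transport of the ball of radius $100$ is unchanged by a homotopy through paths whose initial segments move $o$ by at most $50$. A loop is \new{trivial} if it fixes this ball.

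A section \new{realizes} a foliation if, continued along paths by transport, it is constant on leaves and piecewise isometric on transversals. A pattern is \new{realizable} if its standard position is realized by a section, for some $\tau_1$ and $x\in\cS$.

A \new{procedure} is a finite list of tightenings and cuts. The size of each cut is a continuous function of the vectors $\xi$ of the preceding patterns, supported where the current pattern is within the allowed distance of $w$. A cut of size zero does nothing.

\begin{proposition}\label{Prop:Survive}
There is a constant $A_0$ with the following property. For every procedure there is a pattern of area at most $A_0$ on which the whole procedure is defined, and for which all the resulting patterns are realizable.
\end{proposition}

\begin{lemma}\label{Lem:Cone}
Suppose that a section realizes a cone on a ball $B$.
\begin{enumerate}
\item Every short loop in $B$, or in a slightly larger concentric ball, is trivial.
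\item Let a foliated disk or sphere be mapped to $M$ so that its short loops are trivial. If the foliation is realized by a section over it, then it is tame after a subdivision.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Project the loop radially into $B$. Let $z$ be the point of its image in the tree of the cone which is nearest to the root, and base the loop over $z$. Push the loop inward by truncating its radial coordinate. In the tree this cuts off excursions, until the loop lies over $z$. As long as homotopy invariance applies, the section takes along the new loop only values which it took along the old one. So it applies throughout. The final loop contracts in an arbitrarily small neighborhood of the fiber over $z$, since this fiber contains the cap over the part of the tree beyond $z$.

(2) Subdivide so that the section is isometric on the transversals of each triangle, and these have length at most one. If a leaf met a triangle at two levels, it would form a short loop with a transversal. This loop is trivial, so the section would take the same value at both levels, which is impossible.
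\end{proof}

\subsection{Proof of Proposition \ref{Prop:Survive}}
\setcounter{claim}{0}
Let $x\in Y_0\cap\cS$. By the choice of $\tau_0$, the vertices of each of its simplices give well-defined points of the tree, at mutual distance at most $10^{-3}$. Let $p(x)$ be the list of these distances. It lies in a compact set $P$ independent of $\tau_1$, and depends only on $\pi(x)$. Let $u_0$ send each point of the simplex to the weighted barycenter of these points. This is a piecewise affine map to a finite tree, and its foliation depends continuously on $p$ alone.

The equality $|\tr\hol(\mer)|=|\mu|$, together with the bounds defining $Y_0$, forces the vertices of $\mer$ to follow a geodesic at full speed. The edges along leaves of $\beta$ have cost zero. Hence $u_0$ realizes $10^4\beta$ on $\partial M$ without any fold, and has the value $o$ at the boundary vertices of $\tau_1$.

\begin{claim}
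Starting from $u_0$, one can reach the standard position of a pattern of bounded area, and then follow the procedure, in finitely many steps $u\mapsto u'$ with the following properties. Each step applies to any almost flat connection of which $u$ is a section.
\begin{enumerate}
\item[(a)] $u'$ is within $1/10$ of $u$, and agrees with $u$ on $\partial M$.
\item[(b)] The number of steps, the number of triangles in the foliations, and a modulus of continuity of $u'$ are bounded independently of $\tau_1$.
\item[(c)] The foliation of $u'$ depends only on $p$, and continuously on those $p$ which occur.
\item[(d)] Each value of $u'$ is a value of $u$ transported along a short path depending only on $p$. The same path serves for nearby $p$, with arbitrarily small error.
\end{enumerate}
\end{claim}
\begin{proof}
Let $r$ increase from $0$ to $1$ in small steps. On the concentric copy $r\Delta$ of each tetrahedron of $\tau$, replace the section by the cone on the map $\partial(r\Delta)\to T(\partial(r\Delta))$. Next do the same in each interior face, using the tree of the concentric triangle and coning the tetrahedra again after each step. Then deform the parametrizations of the edges to constant speed, again in small steps. We arrive at a pattern, whose area is bounded in terms of $\tau_0$. Each move of the procedure is one further step.

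In each step, the new foliation of a face or sphere is assembled from parts of old foliations. For a tightening, two paired points lie on one leaf of $\Delta$, so $u$ has equal values at them by Lemma \ref{Lem:Cone}(1). In particular no points are paired on a boundary edge. For a cut, map $D^+$ to $M$ cell by cell, respecting the maps to the trees up to a small error. The section varies by $O(t)$ on it. By Lemma \ref{Lem:Cone}(1), applied in each tetrahedron, the values of $u$ give a single map from $D^+$ to the tree which realizes its foliation. We use these values on the new arcs.

Thus each new foliation is realized, inside a ball in which short loops are trivial. By Lemma \ref{Lem:Cone}(2) it is tame. By induction the numbers of triangles are bounded, and so are the diameters of the trees. Every tree metric is therefore an infimum over chains of bounded length in the previous pseudo-metrics. This gives (c), and uniform continuity in $r$ during the preliminary steps. The level $g_0$ of a cut is continuous too, since the size decreases with slope at most $-1$ as $g_0$ rises to $\max_\Gamma g$.

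To define the new cone at a point $y$, choose a boundary point with the same image in the new tree. The old and new trees are close, so this point is joined to $y$ by a short path, and we transport its value along that path. By Lemma \ref{Lem:Cone}(1) the result is independent of the choices. This gives (a), (b) and (d).
\end{proof}

Choose an invariant $\omega$ with $f(\omega)\ne0$, and let $Z_0=\{(p(x),x):x\in Y_0\cap\cS\}$. It carries $\omega$ by \eqref{Eq:Start}.

\begin{claim}
If $\tau_1$ is fine enough, then for each $j\ge0$ there is a compact saturated set $Z_{j+1}\subset P\times\cS$ carrying $\omega$ with the following property. For every $(p,x)\in Z_{j+1}$, the connection $x$ has a section which realizes the foliation obtained from $p$ after $j$ steps, and whose values are close to $o$.
\end{claim}
\begin{proof}
By (b), we may choose $\tau_1$ so that all the sections vary by less than a given $\delta_0$ on each star. We may also suppose that each edge moves $o$ by less than $\delta_0$ on $Y_0$.

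The point $u_0(v)$ lies on the segment between two vertices of a simplex of $\tau_0$. So it is within $\delta_0$ of the point given by some vertex of $\tau_1$ on the edge joining them. This is tested by distances to the vertices of the simplex, and so is an open saturated condition. We get a rule on $Z_0$. Let $Z_1$ be its result.

Given $Z_j$ with $j\ge1$, cover its projection to $P$ by finitely many open sets on which the paths of (d), for all interior vertices, have error less than $\delta_0$. Suppose that the values of $u$ are within $\delta_j$ of $o$. Then all the points $o_{i,v}$ are within $\delta_j+\delta_0$ of $u'(v)$. So we have a rule, with $\delta=2(\delta_j+\delta_0)$. Let $Z_{j+1}$ be its result. The section $\gamma u'$ of $\gamma x$ has values within $\delta_{j+1}=4(\delta_j+\delta_0)$ of $o$, and it is a section of every connection at distance at most $\rho$ from $\gamma x$. The number of steps is fixed, so all the $\delta_j$ are small when $\delta_0$ is. In particular the matrices of $\gamma x$ have norm less than $\kappa$. By Lemma \ref{Lem:Gauge}, each $Z_{j+1}$ carries $\omega$.
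\end{proof}

The last of these sets is non-empty. Any parameter $p$ occurring in it gives the required pattern. \qed

\section{Estimation of the complexity}\label{Sec:Complexity}

\subsection{A procedure with no survivors}

\begin{proposition}\label{Prop:Die}
Suppose that $s$ is not a boundary slope. For every $A_0$ there is a procedure which cannot be completed, through realizable patterns, from any pattern of area at most $A_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm:Functional}]
If $s$ were not a boundary slope, Propositions \ref{Prop:Survive} and \ref{Prop:Die} would contradict each other.
\end{proof}

For the rest of the paper, assume that $s$ is not a boundary slope. Let $N$ be a complementary region of a normal surface or lamination. An embedded disk $D\subset N$ with boundary in a leaf is \new{reducing} if $\partial D$ bounds no disk of area at most $|D|$ in that leaf. It is a \new{boundary disk} if instead $\partial D$ consists of an arc in a leaf and an arc crossing an annulus of $N\cap\partial M$.

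\begin{lemma}\label{Lem:Disks}
There is an integer $a$ such that, for every normal pattern $w$, the lamination $\Lambda_w$ has a boundary disk or a reducing disk of area at most $a$.
\end{lemma}

The proof is postponed to the last subsection.

\begin{lemma}\label{Lem:Fatal}
If $\Lambda_w$ has a boundary disk, then no pattern with $\xi$ close to $\xi(w)$ is realizable.
\end{lemma}
\begin{proof}
Extend the disk across the leaves to a small depth $t$. Its boundary now consists of a transversal of length $2t$ in $\partial M$ and an arc in a leaf. Consider a section realizing a nearby pattern. It varies by $O(t)$ on the disk, so the boundary loop is trivial. It moves by exactly $2t$ along the transversal, and by arbitrarily little along the other arc. This is a contradiction.
\end{proof}

We shall use \textit{Dehn's lemma with area}: if a simple curve in the boundary of a 3-manifold bounds a singular disk, then it bounds an embedded disk of no greater area. The usual tower proof \cite{He} gives this. At the top of the tower, the curve divides a boundary sphere into two disks whose total area is at most twice the given one. Cutting and pasting on the way down does not increase area.

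\subsection{Calculation of the complexity}
A finite sequence of patterns, together with the foliations of the disks which are cut, is described by finitely many band widths. These satisfy homogeneous linear equations with integer coefficients. Take a nearby rational solution with the same zero entries, and multiply it by a common denominator. We obtain a sequence of surfaces related by moves of the same kind, and after rescaling all numerical data change arbitrarily little. So we argue as though patterns were surfaces. All counts are divided by the denominator when they are compared with $\xi$, $\theta$, $\sigma$ or $\varepsilon$.

Put $\bar a=2a+1$. The \new{complexity} $\Phi(F)$ of a surface is the sum, over its components $F'$, of
\[
\begin{cases}
\bar a\,(3-2\chi(F'))+|F'|&\text{if $F'$ is not a sphere,}\\
\max\{|F'|-\bar a,\,0\}&\text{if $F'$ is a sphere.}
\end{cases}
\]
No component is a disk or a projective plane, so $\Phi\ge0$. A sphere of area at most $\bar a$ is \new{small}. The \new{gain} of an operation is the decrease in $\Phi$.

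\begin{lemma}\label{Lem:Phi}
Compress $F$ along a disk $D'$ with $|D'|\le a$. If every disk in $F$ bounded by $\partial D'$ has area at least $|D'|$, the gain is non-negative. If every such disk has area greater than $|D'|$, and $\partial D'$ is not on a small sphere, the gain is at least one. In particular, cleaning and tightening have non-negative gain.
\end{lemma}
\begin{proof}
If $\partial D'$ bounds no disk, the sum of $3-2\chi$ over the non-spheres drops by at least one, and the gain is at least $\bar a-2a=1$. If it bounds a disk $E$ in a non-sphere, the gain is $|E|-|D'|-\max\{|E|+|D'|-\bar a,0\}$. If it divides a sphere into $E_1$ and $E_2$, the new spheres have areas $|E_i|+|D'|$. In both cases the assertions follow from $2|D'|<\bar a$.
\end{proof}

\begin{lemma}\label{Lem:Cut}
Suppose that $\Lambda_w$ has a reducing disk of area at most $a$. Then there are such a disk $D$, an edge $e$ of a face $\Delta$, and constants $\varepsilon_0,C>0$ with the following property. If $|\xi(\lambda)-\xi(w)|\le\varepsilon\le\varepsilon_0$ and $\sigma\le\varepsilon_0$, then the cut of size $\sigma$ along $D$, followed by the tightening of $(\Delta,e)$, has gain at least $\max\{0,\ \sigma/C-C\varepsilon\}$.
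\end{lemma}
\begin{proof}
\setcounter{claim}{0}
Choose $D$ of least area in $N$ for its boundary. By Dehn's lemma with area, it is least among singular disks as well. We may assume that it meets faces in arcs and tetrahedra in disks. The dual graph of a normal leaf immerses in the dual graph of $\tau$. So a loop in a leaf which bounds a disk missing the edges bounds such a disk in the leaf, and hence $|D|\ge1$.

Choose a collar arc $\ell$ of $\Gamma$ which is outermost in its face $\Delta$: the chords of $\Lambda_w$ crossing it reach an edge $e$ without crossing another collar arc. Let $F$ be the surface of $\lambda$. Each piece of $F$ lies within $C\varepsilon$ of a single point of the tree of $w$, and the pieces which are not normal disks have total area at most $C\varepsilon$.

A leaf in $D^+$ is \new{long} if it crosses $\ell$ at $k\ge10\bar a$ points with depth between $C\varepsilon$ and $t-C\varepsilon$. A point of $F\cap\Gamma$ is \new{regular} if a ball about it in $F$, of a large fixed combinatorial radius, consists of normal disks running parallel to the boundary leaf within this range of depths. The points which are not regular have measure at most $C'\varepsilon$. A regular point lies on a long leaf or on a circle which copies $\partial D$ once. We call a circle of the latter kind \new{parallel}.

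The final tightening is complete, since $\varepsilon_0$ is small. We process the leaves one at a time, and may perform part of that tightening early.

\begin{claim}
Cutting a long leaf, followed by part of the tightening, gains at least $k/2$.
\end{claim}
\begin{proof}
The $k$ chords in question reach $e$ without meeting $\Gamma$ again. The cut joins at least $k-2$ of them in pairs, making arcs which return to $e$ and lie in one component. Push these across $e$, with any arcs they enclose. The area of that component drops by at least $k-2$. The cut itself raises $\Phi$ by at most $2a$. So the gain is at least $k-2-2a-\bar a\ge k/2$.
\end{proof}

\begin{claim}
If an arc $c$ is cut and $|D_c|>0$, then $c$ is long.
\end{claim}
\begin{proof}
If $c$ stayed at depth greater than $t/2$, then $D_c$ would contain the inner half of the collar. This is impossible since $\sigma\ll t$. So $c$ crosses the outer half. If it is not long, there is an interval of depths there, of length at least $t/(50\bar a)$, in which it misses $\ell$. Start at a regular point of $\ell$ near the middle of this interval, follow its leaf once round the collar, and close up along $\ell$. This curve separates the collar and misses $c$, a contradiction.
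\end{proof}

\begin{claim}
If a circle $c$ about to be cut bounds a disk $E$ in the current surface, then $|E|\ge|D_c|$.
\end{claim}
\begin{proof}
Otherwise replace $D_c$ by $E$ in $D^+$. This gives a singular disk of area less than $|D|$. As $|E|<a$, every piece meeting $E$ is within $a+1$ pieces of one meeting $D^+$. Only finitely many cells of $N$ are this close to $D$. For small $t$ and $\varepsilon$, each edge point, arc and piece of the new disk lies within $2t$ of one of these cells, in the relevant tree of $w$. The cell is unique, and incidences are respected. Since the cells are contractible, we can map the new disk cell by cell into $N$, with boundary $\partial D$ and the same area. This contradicts the choice of $D$.
\end{proof}

By these claims and Lemma \ref{Lem:Phi}, every step has non-negative gain.

It remains to bound $\sigma$. The regular points on long leaves which are cut are at most a constant times the gain in number, by Claim 1. The same holds for the parallel circles within a bounded distance of those leaves. Parallel circles which are isotopic in $F$ minus the edges pass through a common normal disk, so each such isotopy class has boundedly many members. It therefore suffices to count the parallel circles $c$ which are cut first in their class, and are far from the long leaves which are cut.

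Such a circle bounds no disk $E$ of area at most $|D|$ at any time before it is cut. Indeed, if $E$ lay in the original surface, it would project to the boundary leaf, and $D$ would not be reducing. Otherwise $E$ contains a cap of an earlier parallel circle. This cap has area $|D|\ge1$, so the rest of $E$ is an annulus of area zero, and $c$ is not first in its class.

By Lemma \ref{Lem:Phi}, either cutting $c$ gains at least one, or $c$ lies on a small sphere. In the second case, the step which put $c$ on a small sphere had positive gain, since otherwise $c$ lay in a disk of area at most $|D|$. A small sphere contains boundedly many of these circles. Hence $\sigma\le C(\text{gain}+C\varepsilon)$ for a suitable $C$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Die}}
\setcounter{claim}{0}
The initial complexity is at most some $\Phi_0$ depending on $A_0$. Let $\mathcal N$ be the compact set of vectors $\xi(w)$ of normal patterns of area at most $(\bar a+1)\Phi_0+1$. Let $k-1$ be the dimension of the space of vectors $\xi$.

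To each $w$ in $\mathcal N$ we assign a radius $r(w)$. If $\Lambda_w$ has a boundary disk, take the radius given by Lemma \ref{Lem:Fatal}. Otherwise Lemmas \ref{Lem:Disks} and \ref{Lem:Cut} apply. Choose $\eta(w)<1/(8k)$, much smaller than $\varepsilon_0$ and than the inverses of all the constants attached to the disk, and put $r(w)=\eta(w)^{4k+2}$.

The balls with these radii cover $\mathcal N$. Take a finite refinement of multiplicity at most $k$. We get points $w_i$ and continuous functions $0\le\phi_i\le1$, supported in the balls about the $w_i$, such that at most $k$ are non-zero at any point and $\max\phi_i=1$ near $\mathcal N$. Discard the indices with a boundary disk, whose $\phi_i$ vanish on realizable patterns. Number the others so that $\eta_1\le\eta_2\le\cdots$. Let $\psi_i$ be a continuous cutoff, equal to $1$ within $\eta_i/2$ of $\xi(w_i)$ and to $0$ beyond $\eta_i$.

A \new{sweep} consists of the tightenings of all pairs $(\Delta,e)$, for tetrahedra $\Delta$, in a fixed order. A \new{round} consists of the following.
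\begin{enumerate}
\item So many sweeps that in at least $\bar a$ of them all tightenings are complete. This number can be fixed in advance, because the area in a given round is bounded and an incomplete tightening lowers it by $2\theta$.
\item One more sweep. Let $\xi_0$ be the resulting vector.
\item For $i=1,2,\dots$ in turn, the cut and tightening of Lemma \ref{Lem:Cut} for $w_i$, with size $\sigma_i=\eta_i\,\phi_i(\xi_0)\,\psi_i(\xi)$. Here $\xi$ is the current vector.
\end{enumerate}
By Lemmas \ref{Lem:Phi} and \ref{Lem:Cut}, each tightening in (1) and (2), and each pair in (3), has non-negative gain. We show that there is $\zeta>0$ such that a round through realizable patterns gains at least $\zeta$. More than $\Phi_0/\zeta$ rounds then form the required procedure. So suppose that a round gains less than $\zeta$. The constants in $O(\zeta)$ below may depend on the finite cover, but not on the round.

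\begin{claim}
For small $\zeta$ there is an index $j$ with $\phi_j(\xi_0)=1$.
\end{claim}
\begin{proof}
No sphere is normal. So a small sphere loses area in every sweep whose tightenings are complete, and the small spheres present at the start disappear during (1). A step of (1) which creates small spheres of positive area from another component gains at least one. Thus the small spheres have total area $O(\zeta)$ after (1).

It follows that the area is then at most $(\bar a+1)\Phi_0+O(\zeta)$. It also follows that the area never falls by more than $O(\zeta)$ below this value during the round. Indeed, the sum of $3-2\chi$ over non-spheres does not increase, and the loss of a sphere which is not small gains at least one.

So the sweep (2) removes area $O(\zeta)$. Each of its tightenings is complete and moves $\xi$ by $O(\zeta)$. Hence the defect at $\xi_0$ is $O(\zeta)$, and $\xi_0$ is close to $\mathcal N$.
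\end{proof}

\begin{claim}
Put $S_i=\sum_{l\le i}\sigma_l/\eta_l$. Then $S_j\le\eta_j/8+O(\zeta)$.
\end{claim}
\begin{proof}
The tightenings in (3) remove at most the area added by the cuts, plus $O(\zeta)$. By the choice of the $\eta_l$, the vector $\xi$ has therefore moved by at most $S_{i-1}+O(\zeta)$ before the $i$-th cut. If $\sigma_i>0$, its distance from $\xi(w_i)$ is at most $r(w_i)+S_{i-1}+O(\zeta)$. Lemma \ref{Lem:Cut} then gives
\[
\sigma_i\le\eta_i^{-2}\bigl(r(w_i)+S_{i-1}\bigr)+O(\zeta),\qquad
S_i\le\eta_i^{-4}\bigl(r(w_i)+S_{i-1}\bigr)+O(\zeta).
\]
At most $k$ of the $\sigma_i$ are positive, and the $\eta_i$ increase. So $S_j$ is at most a sum of $k$ terms $\eta_l^{-4k}r(w_l)=\eta_l^2$ with $l\le j$, plus $O(\zeta)$.
\end{proof}

For small $\zeta$, the vector $\xi$ is thus within $\eta_j/2$ of $\xi(w_j)$ at the $j$-th cut. Then $\sigma_j=\eta_j$ and $S_j\ge1$, contrary to Claim 2. \qed

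\subsection{Existence of disks}
It remains to prove Lemma \ref{Lem:Disks}. It is a quantitative form of the criterion of \cite{FO}.

\begin{proof}[Proof of Lemma \ref{Lem:Disks}]
\setcounter{claim}{0}
It suffices to show that every two-sided normal surface $F$ with boundary slope $s$ has a reducing or boundary disk made of a bounded number of cells. Indeed, given $w$, take for $F$ a large even multiple of a rational vector very close to $w$, in the smallest rational subspace containing $w$. The disk cannot lie entirely between parallel normal disks. Within a bounded distance of the remaining cells, the complements of $F$ and of $\Lambda_w$ have the same cell structure. So the disk is one for $\Lambda_w$ too.

Suppose that $F$ runs through a sequence for which there is no such bound. The word ``bounded'' refers to this sequence, and we pass to subsequences freely. Let $X$ be $M$ cut along $F$, with an external collar attached along $\partial M$. The regions between parallel normal disks, arcs and edge points form, together with this collar, an $I$-bundle whose complement has boundedly many cells. We ignore components of $X$ contained in this bundle. Call a component of the bundle \textit{large} if it meets the collar or contains an unbounded number of edge segments. The complement $X_0$ of the large components is bounded, and its frontier consists of vertical annuli. A \textit{monogon} is a disk in $X$ bounded by a fiber of a large component and an arc in $F$.

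\begin{claim}
There is no bounded singular monogon.
\end{claim}
\begin{proof}
Suppose there is one. If its fiber is within a bounded distance of $\partial M$ in the bundle, extend it by a vertical rectangle to $\partial M$. The loop theorem then gives a bounded boundary disk. Otherwise enlarge $X_0$ by a bounded part of the bundle so as to contain the monogon, and extend the monogon to the frontier of what remains of the large components. The loop theorem gives a bounded embedded monogon $D_0$ there. In both cases we apply it to loops of odd intersection with the annuli. Its proof uses each arc of the original boundary at most twice, so the new boundary crosses the annuli once.

If the component adjacent to $D_0$ has boundedly many edge segments, it meets the collar, and we get a bounded boundary disk as before. Otherwise take a bounded disk in its base, adjacent to the fiber, over which lie more than $|D_0|$ edge segments. Consider a regular neighborhood of $D_0$ and the bundle over this disk. Its frontier is a disk of area $2|D_0|$, whose boundary bounds a disk of greater area in $F$. As $F$ has no sphere component, this is a bounded reducing disk.
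\end{proof}

\begin{claim}
Let $c_0\subset F$ be a bounded simple closed curve which bounds a disk in $X$. Then $c_0$ bounds a disk of bounded area in $F$.
\end{claim}
\begin{proof}
The curve $c_0$ is unknotted, with zero framing, and has finitely many positions in $\tau$ up to normal isotopy. So it bounds an embedded disk $Q\subset M$ made of boundedly many linear triangles, with interior transverse to $F$. The circles of $Q\cap F$ fall into boundedly many parallel families. All but boundedly many of the cells into which $F$ and $\tau$ cut $Q$ are vertical rectangles in the bundle. We show, from the innermost circles outward, that each circle $c$ is bounded and bounds a disk in $F$ of area at most that of its subdisk $Q_c$.

Replace the subdisks of the circles immediately inside $c$ by their disks in $F$. This gives a singular disk in $X$ with boundary $c$ and area at most $|Q_c|$. If $c$ is unbounded, this disk contains an unbounded strip of vertical rectangles with both sides on $c$. Each cell of $X$ meets $Q$ boundedly often, so the strip lies in a large component. An outermost such strip cuts off a bounded singular monogon, contrary to Claim 1. So $c$ and the singular disk are bounded. Dehn's lemma with area gives a bounded embedded disk. It is not reducing, which is the assertion for $c$.
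\end{proof}

A disk of bounded area in $F$ cannot contain a side of a large component. So by Claim 2, $F\cap X_0$ is incompressible in $X_0$. If a frontier annulus is compressible in $X_0$, both its boundary circles therefore bound disks in $F\cap X_0$, and it lies on a sphere in $\partial X_0$. Split $X$ along a parallel sphere and cap off with balls. This does not affect compressibility or boundary compressibility of $F$. It produces a piece $D^2\times I$, which we add to the bundle.

After these additions, no large component has a disk as base. Otherwise a boundary circle of its frontier annulus would bound a disk of unbounded area in $F$, and also a bounded one by Claim 2, giving a sphere. So the remaining frontier annuli are incompressible.

Take a compressing or boundary compressing disk for $F$ which meets these annuli minimally. It meets them only in vertical arcs. If there were any, an outermost subdisk away from $\partial M$ would be a monogon. There is none in an $I$-bundle, and there is none in $X_0$ by Claim 1, as $X_0$ is bounded. So the disk lies in $X_0$ or in the bundle, and both are impossible. Hence $F$ is essential and $s$ is a boundary slope, contrary to our assumption.
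\end{proof}

\end{document}
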